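\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\title{On $\omega$-categorical groups and rings with fsg, NTP$_2$ or NIP$_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an $\omega$-categorical group or ring is nilpotent-by-finite if it has fsg, or NTP$_2$, or is $n$-dependent for some $n$. We also show that the Fitting subgroup of an arbitrary $\omega$-categorical group is nilpotent.
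\end{abstract}
\footnotetext{2020 Mathematics Subject Classification: 03C45, 03C35, 20A15, 20F19.}
\footnotetext{Key words and phrases: $\omega$-categorical group, $\omega$-categorical ring, fsg, NTP$_2$, $n$-dependence, Wilson's conjecture}

\section{Introduction}

An $\omega$-categorical group or ring which is tame in some model-theoretic sense is expected to be nilpotent-by-finite. For groups, the main obstacle is Wilson's conjecture \cite{Wi}, according to which every locally nilpotent, $\omega$-categorical group is nilpotent.

The expectation was confirmed for stable rings in \cite{BR}, for stable groups in \cite{BCM}, and for groups without the strict order property in \cite{Ma}. Krupi\'nski \cite{Kr} confirmed it for rings with NIP and for groups having both NIP and fsg (finitely satisfiable generics). He conjectured that NIP alone suffices for groups. Dobrowolski and Wagner \cite{DW} treated rings with NTP$_2$, and showed that $\omega$-categorical groups of finite burden are even virtually finite-by-abelian. Our starting point is the following theorem of Dobrowolski and Krupi\'nski \cite{DK}. In it, \emph{generically stable} means that fsg holds and, in addition, some global generic type is generically stable.

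\begin{fact}\label{DK}
Generically stable, $\omega$-categorical groups and rings are nilpotent-by-finite.
\end{fact}

Recent progress on Wilson's conjecture has come from Engel conditions. It holds for $4$-Engel groups of odd exponent \cite{dE2}, and for $p$-groups whose $3$-generated subgroups have class less than $p$ \cite{dET}. Its analogue for $n$-Engel Lie algebras of characteristic $p\geq n$ is proved in \cite{dET}, and NIP nil rings and Lie algebras are studied in \cite{dEDT}.

We prove three theorems. The first removes generic stability from Fact \ref{DK}. The remaining hypothesis is strictly weaker (Remark \ref{example}).

\begin{maintheorem}\label{T1}
Every $\omega$-categorical group or ring with fsg is nilpotent-by-finite.
\end{maintheorem}

The second needs no generic types. It proves Krupi\'nski's conjecture, and much more than it asks for. Only the case of rings with NTP$_2$ is contained in \cite{DW}.

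\begin{maintheorem}\label{T2}
Every $\omega$-categorical group or ring whose theory has NTP$_2$, or is $n$-dependent for some $n$, is nilpotent-by-finite.
\end{maintheorem}

The third has no tameness assumption at all, and is used to prove the second. The Fitting subgroup $\Fit(G)$ is the product of all nilpotent normal subgroups of $G$.

\begin{maintheorem}\label{T3}
The Fitting subgroup of every $\omega$-categorical group is nilpotent.
\end{maintheorem}

\begin{maincorollary}\label{C4}
Let $G$ be a locally nilpotent, $\omega$-categorical group. If, for some $k$, all $k$-generated subgroups of $G$ have class less than $2^k-1$, then $G$ is nilpotent. Moreover, all $\omega$-categorical groups of exponent $4$, $5$ or $7$, and all $\omega$-categorical $4$-Engel groups, are nilpotent.
\end{maincorollary}

Two stronger statements are not proved here. One is Wilson's conjecture itself. By Corollary \ref{C4}, it would follow from any subexponential bound in $k$ on the class of finite $k$-generated groups of each fixed prime power exponent. The other is that nilpotent can be replaced by abelian in Theorem \ref{T1}, which would settle the old question of whether stable, $\omega$-categorical groups are abelian-by-finite. In Theorem \ref{T2} this replacement is impossible, because of the infinite extraspecial $p$-groups.

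\section{Preliminaries}

Throughout, $T$ is an $\omega$-categorical theory, and \emph{definable} means definable with parameters in $T^{eq}$. We work in the countable model, except when discussing global types. The subgroups and ideals of finite index that we produce are definable, so the conclusions hold in all models.

We use the following consequences of Ryll-Nardzewski's theorem without comment. A set invariant over finitely many parameters is definable. An invariant function from tuples of a fixed length to $\omega$ is bounded. Definable groups and rings are locally finite. A definable group has finite exponent, has only finitely many characteristic subgroups (all definable), and is finite or $\omega$-categorical as a pure group.

We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}x^y$. Longer commutators are left-normed, and $\gamma_i(G)$ is the lower central series. We have
\begin{equation}\label{comm}
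[x,yz]=[x,z][x,y]^z\quad\mbox{and}\quad [xy,z]=[x,z]^y[y,z].
\end{equation}
For $x\in G$, put $N(x)=\langle x^G\rangle$ and $N^-(x)=[N(x),G]$. Both families are uniformly definable.

For a finite, non-abelian, simple group $S$, let $B(S)$ be the group of continuous functions from the Cantor space $X$ to $S$. Let $B^-(S)$ be the subgroup of functions which are trivial at one fixed point. The next fact is due to Wilson \cite{Wi}; for (i) see also \cite{Ap}.

\begin{fact}\label{wilson}
(i) A countably infinite, $\omega$-categorical, characteristically simple group is an elementary abelian $p$-group, or a perfect $p$-group, or is isomorphic to some $B(S)$ or $B^-(S)$.\\
(ii) A solvable, locally nilpotent, $\omega$-categorical group is nilpotent.
\end{fact}

Let $H$ be $B(S)$ or $B^-(S)$, and let $\B$ be the Boolean ring of supports of elements of $H$. For $e\in\B$, let $H_e$ consist of the functions with support contained in $e$. The normal closure in $H$ of an element with support $e$ is $H_e$. Hence $\B$ is interpretable in $H$, as the lattice of normal closures of single elements.

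Rings are associative and need not have a unit. For the Jacobson radical $J(R)$, which is definable, we have the following by \cite{BR} and \cite{Ch2}.

\begin{fact}\label{rings}
If $R$ is an $\omega$-categorical ring, then $J(R)$ is nilpotent, and $R/J(R)$ is a subdirect product of full matrix rings over finite fields, of bounded cardinality.
\end{fact}

A definable group $G$ has \emph{fsg} if there are a global type $p$ in $G$ and a small model $M$ such that every left translate of $p$ is finitely satisfiable in $M$. A ring has fsg if its additive group does. We need the following from \cite[Section 4]{HPP}.

\begin{fact}\label{fsg}
If $p$ witnesses fsg for $G$, then $p$ is generic. The smallest type-definable subgroup of bounded index, $G^{00}$, exists and is the stabilizer of each global generic type.
\end{fact}

A definable group is \emph{connected} if it has no proper definable subgroup of finite index. Apart from connectedness, we will use only one consequence of fsg.

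\begin{definition}
A definable group $G$ has property (F) if for every uniformly definable family of subgroups of $G$ there is a finite $F\subseteq G$ which is contained in no proper subgroup from the family. We call $F$ a test set for the family.
\end{definition}

Connectedness and (F) do not depend on the model, and both pass to definable quotients.

\begin{lemma}\label{F}
If $G$ has fsg, then $G^{00}$ is a definable, connected subgroup of finite index with property (F).
\end{lemma}
{\em Proof.} The group $G^{00}$ is invariant over the parameters defining $G$. So it is definable and has finite index, and it is clearly connected. Some translate $q$ of $p$ concentrates on $G^{00}$. This type is generic, hence $G^{00}$-invariant, and it is finitely satisfiable in $M$.

A proper definable subgroup $D$ of $G^{00}$ is disjoint from one of its cosets, so $D\notin q$. Therefore $G^{00}(M)\not\subseteq D$. By compactness, for $D$ in a uniformly definable family, a fixed finite subset of $G^{00}(M)$ witnesses this. \hfill $\blacksquare$

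\begin{remark}\label{example}
There is an $\omega$-categorical structure whose underlying group has fsg but is not generically stable.
\end{remark}
{\em Proof.} We adapt the Henson graph example of \cite{CG}. Let $(V,P)$ be the Fra\"\i ss\'e limit of finite $\F_2$-vector spaces with a sum-free subset $P$; amalgamate without adding new points to $P$. By quantifier elimination, the formulas $x\neq b$ and $x+b\notin P$, for all $b$, determine a translation-invariant global type $p$.

The graph $x+y\in P$ on $V$ embeds every finite triangle-free graph, so it has infinite chromatic number. The sets $\{b\}$ and $P+b$ contain no edges, so finitely many of them cannot cover $V$. Thus $p$ is finitely satisfiable in $V$, and fsg holds. By Fact \ref{fsg}, every generic type is translation-invariant. It therefore omits the sets $\{b\}$ and $P+b$, and equals $p$. Finally, the formula $x+y\in P$ shatters a Morley sequence in $p$, so $p$ is not generically stable. \hfill $\blacksquare$\\

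A formula $\varphi(x;y)$ has TP$_2$ if there is an array $(a_{ij})_{i,j<\omega}$ such that the formulas $\varphi(x;a_{ij})$ in each row $i$ are pairwise inconsistent, while $\{\varphi(x;a_{i,\eta(i)}):i<\omega\}$ is consistent for every $\eta\in\omega^\omega$. A formula $\varphi(x;y_1,\dots,y_n)$ has IP$_n$ if there are $b^l_j$ ($1\leq l\leq n$, $j<\omega$) and $c_I$ ($I\subseteq\omega^n$) such that $\varphi(c_I;b^1_{j_1},\dots,b^n_{j_n})$ holds exactly when $(j_1,\dots,j_n)\in I$. By compactness, arbitrarily large finite patterns suffice in both cases.

A theory has NTP$_2$ if no formula has TP$_2$, and is $n$-dependent (NIP$_n$) if no formula has IP$_n$. Call a theory \emph{wild} if it has TP$_2$ and has IP$_n$ for every $n$. Theorem \ref{T2} says that groups and rings definable in a non-wild, $\omega$-categorical theory are nilpotent-by-finite.

\begin{lemma}\label{wild}
$T$ is wild in each of the following cases.\\
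(a) Some definable ring has arbitrarily large finite sets of non-zero, pairwise orthogonal idempotents.\\
(b) For distinct primes $q$ and $r$, some infinite definable $r$-group acts definably and faithfully by automorphisms on a definable elementary abelian $q$-group.
\end{lemma}
{\em Proof.} We first find a definable abelian group $V$ and a definable family of its endomorphisms with the following property. For each finite set $\Lambda$ there are non-zero subgroups $V_\lambda$ ($\lambda\in\Lambda$) whose sum is direct, and members $f_I$ ($I\subseteq\Lambda$) of the family, such that $f_I$ restricts to an automorphism of $V_\lambda$ if $\lambda\in I$, and to zero otherwise.

In case (a), let $V_\lambda$ be additively generated by an idempotent $e_\lambda$, and let $f_I$ be multiplication by $\sum_{\lambda\in I}e_\lambda$.

In case (b), the acting group has finite subgroups of unbounded order. A maximal abelian normal subgroup of a finite $r$-group is self-centralizing, and the exponent is bounded. So there is an elementary abelian subgroup $A$ of rank $|\Lambda|$. By Maschke's theorem, $V$ is a sum of irreducible $A$-submodules. Their kernels have index at most $r$ and intersect trivially. Hence we can choose irreducible submodules $V_\lambda$ with kernels $K_\lambda$ of index $r$ such that $A\to\prod_\lambda A/K_\lambda$ is an isomorphism. They are pairwise non-isomorphic, so their sum is direct. Take $f_I=a-1$, where $a\notin K_\lambda$ exactly for $\lambda\in I$.

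Now fix $0\neq v_\lambda\in V_\lambda$. For TP$_2$, take $\Lambda=m\times m$ and $g_i=f_{\{i\}\times m}$. The formulas $g_i(x)=g_i(v_{ij})$ are pairwise inconsistent for fixed $i$, and $\sum_i v_{i,\eta(i)}$ realizes the path $\eta$. For IP$_n$, take $\Lambda=m^n$ and $g^l_j=f_{\{\lambda:\lambda_l=j\}}$. Then $g^1_{j_1}\cdots g^n_{j_n}(\sum_{\lambda\in I}v_\lambda)\neq0$ if and only if $(j_1,\dots,j_n)\in I$. \hfill $\blacksquare$

\section{$\pmb{\omega}$-categorical rings}

In this section we prove the ring parts of Theorems \ref{T1} and \ref{T2}. As in \cite{Kr} and \cite{DK}, Fact \ref{rings} reduces both to the semisimple case.\\

\noindent
{\em Proof of Theorem \ref{T1} for rings.} For $r\in R$, the elements $x\in R^{00}$ with $rx,xr\in R^{00}$ form a definable subgroup of finite index. So $R^{00}$ is an ideal. By Lemma \ref{F}, we may assume that $(R,+)$ is connected and has (F). By Fact \ref{rings}, it remains to show that if moreover $J(R)=0$, then $R=0$.

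Suppose that $R\neq0$, and embed $R$ in a product of rings of cardinality at most $b$. Let $F$ be a test set for the subgroups $\{r\in R:ru\in U\}$, where $u\in R$ and $U$ is an additive subgroup of order at most $b$. Take a non-zero finite subring $R_0\supseteq F$ and a minimal non-zero left ideal $U$ of $R_0$. Some coordinate projection is non-zero on $U$. By minimality it is injective on $U$, so $|U|\leq b$.

Let $0\neq u\in U$. Since $Fu\subseteq U$, we get $Ru\subseteq U$. So the left annihilator of $u$ has finite index, and $Ru=0$ by connectedness. Thus $u$ generates a left ideal of square zero, contradicting $J(R)=0$. \hfill $\blacksquare$\\

\noindent
{\em Proof of Theorem \ref{T2} for rings.} By Fact \ref{rings}, it is enough to show that $T$ is wild if $\bar R=R/J(R)$ is infinite. In that case, for every $m$ there are $m$ distinct ideals of $\bar R$ whose quotients are simple rings with unit. By the Chinese remainder theorem, $\bar R$ maps onto the product of these quotients.

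We lift the units of the $m$ factors to orthogonal idempotents $e_1,\dots,e_m$. Given $e_1,\dots,e_{j-1}$ with sum $e$, let $r$ be any lift of the $j$-th unit, and let $e_j$ be an idempotent power of $r-er-re+ere$. Now Lemma \ref{wild}(a) applies. \hfill $\blacksquare$

\section{$\pmb{\omega}$-categorical groups with fsg}

Property (F) need not pass to subgroups, so we argue by induction through quotients. The key step is the following counterpart of the lemma on coprime actions in \cite[Section 4]{DK}. As there, we reach the last term of the lower central series through iterated commutators, but we need no interpretable rings.

\begin{lemma}\label{module}
Let $G$ be a connected group with (F), acting definably by automorphisms on a definable elementary abelian $q$-group $V$. If $G/C_G(V)$ is nilpotent, then it is a $q$-group.
\end{lemma}
{\em Proof.} Write $G/C_G(V)=Q\times S$, where $Q$ is a $q$-group and $S$ has exponent $d$ prime to $q$. Being a definable quotient of $G$, the group $S$ is connected and has (F). Suppose that $S$ has class $c\geq1$. Then $[g_1,\dots,g_c]$ is central in $S$ and is a homomorphism in each variable.

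Let $F$ be a test set for the subgroups
$$\{g\in S:[g_1,\dots,g_{i-1},g,g_{i+1},\dots,g_c]\mbox{ stabilizes }U\},$$
where $i\leq c$, $g_j\in S$, and $U$ is a subspace of $V$ of dimension at most $d$. Let $B$ be the finite abelian group generated by all $[f_1,\dots,f_c]$ with $f_j\in F$.

Consider an irreducible $B$-submodule $U$ of $V$. It is one-dimensional over a field generated by $d$-th roots of unity, so $\dim U\leq d$. Applying the choice of $F$ to one variable after another, we see that $[g_1,\dots,g_c]$ stabilizes $U$ for all $g_1,\dots,g_c\in S$. In each variable this gives a definable homomorphism from $S$ to the finite group $\Aut(U)$, which is trivial by connectedness. Hence $\gamma_c(S)$ acts trivially on $U$.

By Maschke's theorem, $V$ is a sum of such submodules. So $\gamma_c(S)=1$, a contradiction. \hfill $\blacksquare$\\

\noindent
{\em Proof of Theorem \ref{T1} for groups.} By Lemma \ref{F}, it suffices to prove that a connected group $G$ with (F) is nilpotent. We use induction on the number of characteristic subgroups of $G\neq1$. Let $H$ be a minimal non-trivial characteristic subgroup. Then $H$ is characteristically simple, and $G/H$ is nilpotent by induction. We show that $H\leq Z(G)$. If $H$ is finite, this follows from connectedness. Otherwise, Fact \ref{wilson}(i) leaves two cases.\\[2mm]
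{\bf Case 1.} $H$ is a $p$-group.\\[2mm]
We claim that every $g\in G$ of order prime to $p$ centralizes $H$. If not, there is a finite $g$-invariant subgroup $P\leq H$ with $R:=[P,g]\neq1$. By coprime action, $[R,g]=R$. Put $N=\langle R^G\rangle$ and $N_1=[N,H]N^p$. These are definable normal subgroups of $G$, and $V=N/N_1$ is an elementary abelian $p$-group on which $H$ acts trivially. By Lemma \ref{module}, $g$ acts trivially on $V$. Hence $R=[R,g]\leq N_1$.

By local finiteness, there is a finite subgroup $E\geq R$ such that $R\leq[N_0,E\cap H]N_0^p$, where $N_0=\langle R^E\rangle$. The right-hand side is normal in $E$, so it equals $N_0$. This is impossible for a non-trivial normal subgroup of the finite $p$-group $E\cap H$, and the claim follows.

Thus $G/C_G(H)$ is a $p$-group. Let $F$ be a test set for the centralizers of single elements. The finite group $\langle F\rangle$ induces a $p$-group of automorphisms on the locally finite $p$-group $H$, so it fixes some $h\in H\setminus\{1\}$. Then $h\in Z(G)$. So the characteristic subgroup $H\cap Z(G)$ is non-trivial, and equals $H$.\\[2mm]
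{\bf Case 2.} $H$ is $B(S)$ or $B^-(S)$.\\[2mm]
We show that this case does not occur. The group $G$ acts definably on the Boolean ring $\B$, and $H$ acts trivially. For a prime $q$, let $V_q$ be the additive group of continuous functions $X\to\F_q$ with support in $\B$. Coding a function by the preimages of the non-zero values interprets $V_q$ in $\B$. So $G$ acts definably on $V_q$, with the same kernel as on $\B$. Lemma \ref{module} for $q=2$ and $q=3$ shows that $G$ acts trivially on $\B$. In other words, every $H_e$ is normal in $G$.

For $0\neq e\in\B$ and $s\in S$, let $s_e$ be the function equal to $s$ on $e$ and trivial elsewhere, and put $S_e=\{s_e:s\in S\}$. Let $F$ be a test set for the normalizers of subgroups of order $|S|$. Fix $0\neq e_0\in\B$, and choose a non-empty clopen $e\subseteq e_0$ on which all the functions $(s_{e_0})^f$, for $s\in S$ and $f\in F$, are constant.

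Conjugation by $f$ preserves both factors of $H_{e_0}=H_e\times H_{e_0\setminus e}$. Hence $(s_e)^f$ is the $H_e$-component of $(s_{e_0})^f$, and so it lies in $S_e$. Thus $F$ normalizes $S_e$, and therefore $G$ does. But the normal closure of $S_e$ in $H$ is the infinite group $H_e$, a contradiction. \hfill $\blacksquare$

\section{The Fitting subgroup of an $\pmb{\omega}$-categorical group}

Theorem \ref{T3} rests on the next proposition. Its proof produces infinitely many orbits on triples, in the spirit of Cherlin's theorem on commutative nil rings \cite{Ch1}. For Lie algebras whose principal ideals have bounded class, d'Elb\'ee and Traustason \cite{dET} obtain the necessary commutativity from central polynomials. Here it comes from Nielsen transformations, in Claim \ref{sym}. That claim is a group-theoretic relative of the identity $x^{k-1}y^{k-1}=\pm y^{k-1}x^{k-1}$ considered in \cite{dE1}.

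\begin{proposition}\label{fitting}
An $\omega$-categorical, characteristically simple group $G$ with a non-trivial abelian normal subgroup is abelian.
\end{proposition}
{\em Proof.} Suppose not, so that $G$ is perfect. Since $\Fit(G)$ is non-trivial and characteristic, it equals $G$. By Fitting's theorem, every $N(x)$ is nilpotent. The classes of these subgroups are bounded; let $e\geq1$ be the largest. Put $K(x)=\gamma_e(N(x))$. This is a normal subgroup of $G$, and it is central in $N(x)$.

Call a function $w:G\to G$ \emph{basic} if $w(x)=[x^{g_1},\dots,x^{g_e}]$ for some fixed $g_1,\dots,g_e\in G$. The values at $x$ of the basic functions generate $K(x)$. So the set $\Omega$ of all values of basic functions contains a non-trivial element. It is also invariant under $\Aut(G)$, hence it generates $G$.

By an \emph{arrangement} we mean any way of bracketing a list of entries into an iterated commutator, such as $[[*,*],[*,[*,*]]]$.

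\begin{claim}\label{nonzero}
Every arrangement takes a non-trivial value on some entries from $\Omega$.
\end{claim}
{\em Proof of Claim \ref{nonzero}.} If $Y$ and $Z$ are conjugation-invariant generating sets of $G$, then so is $\{[y,z]:y\in Y,\ z\in Z\}$, because $G$ is perfect. By induction, the values of any arrangement on $\Omega$ generate $G$. \hfill $\square$

\begin{claim}\label{sym}
Let $w_1,\dots,w_m$ be basic. Define $U(x_1,\dots,x_m)$ by putting each $w_i(x_i)$ in exactly one entry of an arrangement, and constants from $G$ in the other entries. Then $U$ is trivial whenever two of its arguments are equal, and $U$ is invariant under even permutations of its arguments.
\end{claim}
{\em Proof of Claim \ref{sym}.} Fix $i\neq j$. The smallest subcommutator containing both $w_i(x_i)$ and $w_j(x_j)$ is $[\alpha,\beta]^{\pm1}$, where $w_j(x_j)$ occurs in $\alpha$ and $w_i(x_i)$ occurs in $\beta$. Then $\alpha\in K(x_j)$. If $x_i=x_j$, then $\beta$ also lies in the abelian group $K(x_j)$, so $U$ is trivial.

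Now change $x_i$ within its coset modulo $N(x_j)$. This leaves $\alpha$ unchanged and replaces $\beta$ by $\beta u$ with $u\in N(x_j)$. Since $u$ centralizes $K(x_j)$, formula (\ref{comm}) gives $[\alpha,\beta u]=[\alpha,u][\alpha,\beta]^u=[\alpha,\beta]$. So $U$ is unchanged when one argument is multiplied, on either side, by another argument or its inverse.

In any two positions we can therefore make the moves
$$(x,y)\mapsto(xy,y)\mapsto(xy,x^{-1})\mapsto(y,x^{-1}).$$
Doing this twice gives $(x,y,z)\mapsto(y,x^{-1},z)\mapsto(y,z,x)$, and $3$-cycles generate the even permutations. \hfill $\square$\\

To dispose of the parity condition, we use arguments in pairs. Call $\mu:G^2\to G$ a \emph{block} if $\mu(x,x')=[w(x),w'(x')]$ with $w,w'$ basic. Interchanging two pairs is an even permutation. So Claim \ref{sym} holds for blocks in place of basic functions, with invariance under all permutations.

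Fix $n\geq1$. By Claim \ref{nonzero}, there are functions
$$D(X_1,\dots,X_n)=[\mu_1(X_1),\dots,\mu_n(X_n)],$$
$$E(Y_1,\dots,Y_n)=[\nu_1(Y_1),\dots,\nu_n(Y_n)],$$
$$C(X,Y)=[\mu_0(X),\nu_0(Y),c],$$
where the $\mu_i,\nu_i$ are blocks and $c\in\Omega$, and pairs $A_0,\dots,A_n,B_0,\dots,B_n\in G^2$, such that
$$\tau:=[D(A_1,\dots,A_n),\,C(A_0,B_0),\,E(B_1,\dots,B_n)]\neq1.$$
For $0\leq i,j,k\leq n$, put
$$t_i=D(A_0,\dots,\widehat{A_i},\dots,A_n),\quad u_i=E(B_0,\dots,\widehat{B_i},\dots,B_n),\quad z_{jk}=C(A_j,B_k),$$
where a hat marks an omitted argument. For $a\in G$, put $h_j(a)=[a,z_{j0},u_0]$. Claim \ref{sym}, applied first to the $A$'s and then to the $B$'s, gives
\begin{equation}\label{rel}
[t_i,z_{jk}]=\begin{cases}[t_0,z_{0k}]&\mbox{if }j=i,\\1&\mbox{if }j\neq i,\end{cases}
\qquad
[a,z_{jk},u_i]=\begin{cases}h_j(a)&\mbox{if }k=i,\\1&\mbox{if }k\neq i.\end{cases}
\end{equation}
The second formula holds for every $a\in G$, since $a$ is just a constant entry. The first formula shows that $h_i(t_i)=\tau$ for all $i$.

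As $c\in\Omega$, the element $c$ lies in an abelian normal subgroup $V$ of $G$, and so do all $z_{jk}$. By (\ref{comm}), for every $a\in G$ the maps $v\mapsto[a,v]$ and $v\mapsto[v,a]$ are endomorphisms of $V$. Put
$$z=\prod_{j=0}^{n}z_{jj}\quad\mbox{and}\quad z'=\prod_{j=0}^{n-1}z_{j+1,j}.$$
From (\ref{rel}) we get, for all $a\in G$:
$$\begin{array}{ll}
[t_i,z]=[t_0,z_{0i}]=[t_{i+1},z']&\mbox{for }i<n,\\[1mm]
[a,z,u_i]=h_i(a)&\mbox{for }i\leq n,\\[1mm]
[a,z',u_i]=h_{i+1}(a)&\mbox{for }i<n,\\[1mm]
[a,z',u_n]=1.&
\end{array}$$

Define a directed graph on $G$ by declaring $a\to b$ when $[a,z]=[b,z']$. If $a\to b$, then $h_i(a)=h_{i+1}(b)$ for $i<n$, and $h_n(a)=1$. There is a walk $t_i\to t_{i+1}\to\dots\to t_n$ of length $n-i$. There is no longer walk from $t_i$, since $t_i=a_0\to\dots\to a_{n-i+1}$ would give
$$\tau=h_i(a_0)=h_{i+1}(a_1)=\dots=h_n(a_{n-i})=1.$$
So the triples $(t_i,z,z')$, for $0\leq i\leq n$, lie in distinct $\Aut(G)$-orbits. As $n$ was arbitrary, this contradicts $\omega$-categoricity. \hfill $\blacksquare$\\

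\noindent
{\em Proof of Theorem \ref{T3}.} The group $\Fit(G)$ is definable and locally nilpotent, and each of its elements has nilpotent normal closure. Take a maximal chain of characteristic subgroups of $\Fit(G)$. Every factor is characteristically simple and has a non-trivial abelian normal subgroup. It is therefore abelian, by Proposition \ref{fitting} (or because it is finite and nilpotent). So $\Fit(G)$ is solvable, and Fact \ref{wilson}(ii) applies. \hfill $\blacksquare$\\

\noindent
{\em Proof of Corollary \ref{C4}.} Suppose that $G$ is not nilpotent. By Fact \ref{wilson}(ii), some factor $H$ of a maximal characteristic series of $G$ is non-abelian. By Proposition \ref{fitting}, no non-trivial element of $H$ commutes with all its conjugates. Choose $z_1=g_1\in H\setminus\{1\}$, and recursively $g_{i+1}\in H$ with
$$z_{i+1}:=[z_i,z_i^{g_{i+1}}]=[z_i,[z_i,g_{i+1}]]\neq1.$$
By induction, $z_k\in\gamma_{2^k-1}(\langle g_1,\dots,g_k\rangle)$. So, for every $k$, the group $G$ has a $k$-generated subgroup of class at least $2^k-1$. This proves the first assertion.

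A finite $k$-generated group of exponent $4$, $5$ or $7$ has class at most $3k$, $6k$ or $51k^8$, respectively, by \cite{GN}, \cite{HNV} and \cite{VL}. So the first assertion applies to these exponents. Finally, finite Engel groups are nilpotent, so an $\omega$-categorical $4$-Engel group is locally nilpotent. By \cite{Tr}, a locally nilpotent $4$-Engel group equals its Fitting subgroup, and Theorem \ref{T3} applies. \hfill $\blacksquare$

\section{$\pmb{\omega}$-categorical groups with NTP$_2$ or NIP$_n$}

After Proposition \ref{fitting}, the main remaining case is that of a $p$-group with no non-trivial abelian normal subgroup. In such a group we alternate two kinds of choices. Some elements are chosen to commute with everything chosen before. Others are chosen in so small a normal subgroup that they do not affect the earlier choices.

\begin{lemma}\label{local}
Let $G$ be a locally finite $p$-group and $x\in G$.\\
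(i) If $x\neq1$, then $x\notin N^-(x)$.\\
(ii) If $u\in N^-(x)$, then $N(xu)=N(x)$.\\
(iii) If a finite subgroup $P$ normalizes a subgroup $K\neq1$, then $C_K(P)\neq1$.
\end{lemma}
{\em Proof.} If $x\in N^-(x)$, then $x\in[\langle x^P\rangle,P]$ for some finite subgroup $P$ containing $x$, which forces $x=1$. This is (i). For (ii), apply (i) to the image of $x$ in $G/N(xu)$. For (iii), let $P$ act on the finite $p$-group generated by a $P$-orbit in $K\setminus\{1\}$. \hfill $\blacksquare$

\begin{proposition}\label{prime}
If a definable $p$-group $G\neq1$ has no non-trivial abelian normal subgroup, then $T$ is wild.
\end{proposition}
{\em Proof.} Every non-trivial normal subgroup of $G$ has trivial centre. In particular, $N^-(x)\neq1$ for $x\neq1$.

\setcounter{claim}{0}
\begin{claim}\label{tp2}
$T$ has TP$_2$.
\end{claim}
{\em Proof of Claim \ref{tp2}.} Let $1\neq M\unlhd G$. We make two observations.

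First, every $x\in M\setminus\{1\}$ has infinitely many $M$-conjugates. Otherwise $M$ would induce a finite $p$-group of automorphisms on the finite group $\langle x^M\rangle$, giving $Z(M)\neq1$.

Second, for every finite $\Delta\subseteq G\setminus\{1\}$ there is $c\in M\setminus\{1\}$ with $N(c)\cap\Delta=\emptyset$. Indeed, as long as $M$ contains some $d\in\Delta$, replace $M$ by $N^-(d)$, which omits $d$ by Lemma \ref{local}(i). After finitely many steps, any non-trivial element of the resulting subgroup will do.

Fix $m$ and put $M_0=G$. For $i=1,\dots,m$, make the following choices. By Lemma \ref{local}(iii), take $x_i\in M_{i-1}\setminus\{1\}$ commuting with all $y_{i'j}$ for $i'<i$. Take $y_{i1},\dots,y_{im}\in M_{i-1}$ such that the conjugates $x_i^{y_{ij}}$ are distinct. Take $c_i\in M_{i-1}\setminus\{1\}$ such that they remain distinct modulo $M_i:=N(c_i)$.

Consider the formulas in the variable $y$ saying that
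$$x_i^{y}\equiv x_i^{y_{ij}}\pmod{N(c_i)}.$$
They are instances of a single formula, independent of $m$, and for fixed $i$ they are pairwise inconsistent. The path $\eta$ is realized by $y=y_{1,\eta(1)}\cdots y_{m,\eta(m)}$, because the factors before the $i$-th commute with $x_i$, and those after it lie in $N(c_i)$. \hfill $\square$\\

For IP$_n$, we first shrink $G$. Let $\mathcal S$ be the family of non-trivial subgroups joined to $G$ by a finite chain of definable subgroups, each normal in the next. If $K\unlhd L$ are definable, then $\Fit(K)$ is a nilpotent normal subgroup of $L$, by Theorem \ref{T3}. By induction along the chain, no member of $\mathcal S$ has a non-trivial abelian normal subgroup.

Let $o(K)$ be the largest order of a $2$-generated subgroup of $K$. Replacing $G$ by a member of $\mathcal S$ with $o$ minimal, we may assume that $o(K)=o(G)$ for all $K\in\mathcal S$.

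\begin{claim}\label{meet}
If $1\neq K\unlhd M\unlhd G$, with $K$ and $M$ definable, then $C_K(P)\neq1$ for every finite $P\leq G$.
\end{claim}
{\em Proof of Claim \ref{meet}.} Let $L\leq K$ be minimal among the non-trivial intersections of $P$-conjugates of $K$. Then $L\unlhd M$, so $L\in\mathcal S$. For each $h\in P$, either $L^h=L$ or $L\cap L^h=1$. By Lemma \ref{local}(iii), it is enough to exclude the second possibility.

If $L\cap L^h=1$, then $L^h$ and $L^{h^{-1}}$ centralize $L$. Take $k_1,k_2\in L$ generating a subgroup of order $o(G)$, and put $k=k_1k_2^h$. As $Z(L)=1$, the product $LC_G(L)$ is direct. It contains $k$ and $k^{h^{-1}}=k_1^{h^{-1}}k_2$, whose projections to $L$ are $k_1$ and $k_2$. Hence $\langle k,k^{h^{-1}}\rangle$ has order at least $o(G)$. It normalizes $L$, so it does not contain $h$. Therefore $|\langle k,h\rangle|>o(G)$, a contradiction. \hfill $\square$\\

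For $c,x\in G$, let $[N(c),x]$ be the subgroup generated by the commutators $[a,x]$ with $a\in N(c)$. It is definable, and it is normal in $N(c)$ by (\ref{comm}). By $\omega$-categoricity there is $r$, independent of $c$ and $x$, such that each of its elements has the form
$$W(\bar a,x):=[a_1,x]\cdots[a_r,x]\quad\mbox{with }\bar a\in N(c)^r.$$

\begin{claim}\label{ipn}
$T$ has IP$_n$ for every $n\geq1$.
\end{claim}
{\em Proof of Claim \ref{ipn}.} Fix $m$. Order the tree $m^{\leq n}$ lexicographically, with each node preceding its extensions. The \emph{leaves} are the nodes of length $n$.

Going through the nodes $\tau$ in this order, we choose elements $x_\tau\neq1$ and a descending chain of non-trivial normal subgroups $M_\tau\leq N(x_\tau)$. We also choose tuples $\bar a_\tau\in G^r$ for $\tau\neq\emptyset$, and elements $y_\tau$ for leaves $\tau$. Start with any $x_\emptyset\neq1$ and $M_\emptyset=N(x_\emptyset)$.

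Let $\tau=\sigma j$ be the next node, where $j<m$, and let $\rho$ be the node treated just before it. Pick $c\in M_\rho\setminus\{1\}$. We have $N(c)\leq M_\rho\leq N(x_\sigma)$. If $x_\sigma$ centralized $N(c)$, then so would $N(x_\sigma)$, and $N(c)$ would be abelian. So $[N(c),x_\sigma]\neq1$. By Claim \ref{meet}, this group contains some $x_\tau\neq1$ which commutes with all entries of the $\bar a_\pi$ and with all $y_\pi$, for $\pi<\tau$. Choose $\bar a_\tau\in N(c)^r$ with
$$x_\tau=W(\bar a_\tau,x_\sigma).$$
If $\tau$ is not a leaf, put $M_\tau=N(x_\tau)$. If $\tau$ is a leaf, choose $y_\tau\in N(x_\tau)$ with $c_\tau:=[y_\tau,x_\tau]\neq1$, and put $M_\tau=N^-(c_\tau)$. The construction ensures that
\begin{equation}\tag{$*$}
\mbox{$y_\pi$ and the entries of $\bar a_\pi$}\quad
\begin{cases}\mbox{commute with }x_\tau&\mbox{if }\pi<\tau,\\ \mbox{belong to }M_\tau&\mbox{if }\pi>\tau.\end{cases}
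\end{equation}

For $1\leq l\leq n$, $j<m$ and $I\subseteq m^n$, put
$$\bar b^{\,l}_j=\prod_{\sigma\in m^{l-1}}\bar a_{\sigma j}\quad\mbox{and}\quad y_I=\prod_{\beta\in I}y_\beta.$$
The products are taken in increasing order, and coordinatewise for tuples. Define $X_\emptyset=x_\emptyset$ and $X_{\sigma j}=W(\bar b^{\,l}_j,X_\sigma)$ for $\sigma\in m^{l-1}$.

Fix a leaf $\alpha$. We check by induction that $X_\tau\equiv x_\tau\pmod{M_\alpha}$ for every initial segment $\tau$ of $\alpha$. Let $\tau=\sigma j$ have length $l$, and consider a factor $\bar a_{\sigma'j}$ of $\bar b^{\,l}_j$. If $\sigma'<\sigma$, then $\sigma'j<\sigma$, so its entries commute with $x_\sigma$. If $\sigma'>\sigma$, then $\sigma'j>\alpha$, so its entries lie in $M_\alpha$. By (\ref{comm}), $[ua,x]=[a,x]$ whenever $u$ commutes with $x$. Hence, modulo $M_\alpha$,
$$X_\tau\equiv W(\bar b^{\,l}_j,x_\sigma)\equiv W(\bar a_\tau,x_\sigma)=x_\tau.$$

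In the same way, $(*)$ shows that modulo $M_\alpha$ the commutator $[y_I,X_\alpha]$ equals $c_\alpha$ if $\alpha\in I$, and is trivial otherwise. Put $y^*=y_{m^n}$. Then $[y^*,X_\alpha]\in c_\alpha N^-(c_\alpha)$, so $N^-([y^*,X_\alpha])=M_\alpha$ by Lemma \ref{local}(ii). Since $c_\alpha\notin M_\alpha$, we conclude that
$$\alpha\in I\iff[y_I,X_\alpha]\notin N^-([y^*,X_\alpha]).$$
Now $X_\alpha$ is a fixed word in $x_\emptyset,\bar b^{\,1}_{\alpha_1},\dots,\bar b^{\,n}_{\alpha_n}$. So the right-hand side is a formula
$$\varphi(y_I,y^*,x_\emptyset\,;\,\bar b^{\,1}_{\alpha_1},\dots,\bar b^{\,n}_{\alpha_n}),$$
where $\varphi$ does not depend on $m$. Thus $\varphi$ has IP$_n$. \hfill $\square$\\

Claims \ref{tp2} and \ref{ipn} prove the proposition. \hfill $\blacksquare$\\

It remains to put the pieces together. Solvable $\omega$-categorical groups were studied in \cite{Ma} and \cite{AM}; what we need about them follows from Lemma \ref{wild}(b) and Fact \ref{wilson}(ii).\\

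\noindent
{\em Proof of Theorem \ref{T2} for groups.} Assume that $T$ is not wild. We show that every definable group $G\neq1$ is nilpotent-by-finite, by induction on the number of its characteristic subgroups. Let $H$ be a minimal non-trivial characteristic subgroup. By induction, $G_1/H:=\Fit(G/H)$ is nilpotent and has finite index in $G/H$. If $H$ is finite, then $C_{G_1}(H)$ is nilpotent and of finite index in $G$. So assume that $H$ is infinite.

The group $H$ is not $B(S)$ or $B^-(S)$, by Lemma \ref{wild}(a) applied to $\B$. It is not a perfect $p$-group, by Propositions \ref{fitting} and \ref{prime}. By Fact \ref{wilson}(i), it is an elementary abelian $q$-group for some prime $q$.

The nilpotent group $G_1/C_{G_1}(H)$ is the direct product of finitely many definable Sylow subgroups. By Lemma \ref{wild}(b), those for primes other than $q$ are finite. So the preimage $G_2\leq G_1$ of its Sylow $q$-subgroup is definable, solvable and of finite index in $G$.

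Let $P\leq G_2$ be finite. Then $P/(P\cap H)$ is nilpotent, and $P$ induces a $q$-group of automorphisms on the $q$-group $P\cap H$. Hence $P$ is nilpotent. Thus $G_2$ is locally nilpotent, and it is nilpotent by Fact \ref{wilson}(ii). \hfill $\blacksquare$

\end{document}
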